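\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ex}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{question}[thm]{Open Question}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vare}{\varepsilon}
\newcommand{\diam}{\operatorname{Diam}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ddb}{i\partial\bar{\partial}}
\newcommand{\KK}{\mathcal{K}^{n,K,D}}

\begin{document}

\title{Sequences of Tori with Ricci Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

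\begin{abstract}
We study when a Gromov-Hausdorff limit of tori with bounded diameter
is again a torus. We prove that a K\"ahler torus of any dimension is
bi-H\"older equivalent to a flat torus, with constants that depend
only on the dimension, the diameter and a lower bound on the Ricci
curvature. Thus every limit of such tori is a torus, whether or not
the sequence collapses. Without the K\"ahler condition we show that,
in every dimension at least five, even a two sided Ricci bound allows
limits which are neither manifolds nor aspherical. Together with the
theorems of Bru\`e-Naber-Semola and Zhou, this determines the
dimensions in which tori are stable under a two sided Ricci bound.
\end{abstract}

\maketitle

\section{Introduction}

Recall the Torus Stability Theorem of Bru\`e, Naber and Semola, which
answered a question of Petrunin: if a sequence of Riemannian tori has
a uniform lower bound on sectional curvature and a uniform upper bound
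on diameter, then each of its Gromov-Hausdorff limits is homeomorphic
to a torus, possibly of lower dimension \cite{BNS}. They proved that a
lower bound on Ricci curvature suffices in dimension three, and asked
whether it suffices in general. Zhou showed that it does not in any
dimension at least four \cite{Zhou}.

Here we consider the two standard ways of strengthening a lower Ricci
bound. One may require the metrics to be K\"ahler, or one may bound
the Ricci curvature from above as well. Zhou examined both in real
dimension four. With a two sided bound he proved that the limit is a
torus. For K\"ahler tori he proved that the limit is a topological
orbifold whose only possible singularities are isolated points modeled
on $\R^4/\{\pm 1\}$ \cite{Zhou}. To our knowledge the K\"ahler case
has remained open in every complex dimension at least two, and the two
sided case in every real dimension at least five. We settle both.

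Neither hypothesis prevents singularities by itself, so the topology
of the torus must play a role:

\begin{ex}\label{ex-kummer}
The Kummer construction gives Ricci flat K\"ahler metrics on the K3
surface which converge without collapsing to $T^4/\{\pm 1\}$. This
limit is not a topological manifold.
\end{ex}

On a K\"ahler torus the metric itself can become singular in the limit:

\begin{ex}\label{ex-cone}
For any $\beta\in(0,1)$ there are K\"ahler metrics on an elliptic
curve, with curvature bounded below and bounded diameter, whose limit
satisfies $d(0,z)=|z|^\beta/\beta$ near the origin. See
Subsection~\ref{subsect-cone} for the details.
\end{ex}

Donaldson-Sun \cite{DS} and Liu-Sz\'ekelyhidi \cite{LS} have shown
that limits of K\"ahler manifolds with Ricci bounds and bounded
diameter are normal projective varieties, provided the sequence is
polarized and noncollapsing. We make neither assumption, and we allow
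the complex structure and the K\"ahler class to vary freely.

\begin{defn}\label{defn-class}
Given $n\in\N$, $K\ge 0$ and $D>0$, let $\KK$ be the class of compact
K\"ahler manifolds, $(M,g,\omega)$, of complex dimension $n$, which
are homotopy equivalent to $T^{2n}$ and satisfy
\be
\Ric_g\ge -Kg \quad\textrm{ and }\quad \diam(M,g)\le D.
\ee
\end{defn}

Such a manifold is biholomorphic to a complex torus
[Lemma~\ref{lem-torus}], so its K\"ahler class contains exactly one
translation invariant form, $\omega_0$. We write $g_0$ for the
corresponding flat metric, and $d$ and $d_0$ for the distances defined
by $g$ and $g_0$.

\begin{thm}\label{main-thm}
There exist $C\ge 1$ and $\alpha\in(0,1)$, depending only on $n$, $K$
and $D$, such that every $(M,g,\omega)\in\KK$ satisfies
\be\label{bi-holder}
C^{-1}\,d_0(x,y)\,\le\, d(x,y)\,\le\, C\,d_0(x,y)^\alpha
\qquad \forall x,y\in M.
\ee
If in addition $\Ric_g\le Kg$, then $C^{-1}g_0\le g\le Cg_0$.
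\end{thm}

No lower bound on volume is assumed. Example~\ref{ex-cone} shows that
one cannot take $\alpha=1$, nor any exponent depending on $n$ alone.
Stability follows from (\ref{bi-holder}):

\begin{thm}\label{thm-limit}
Suppose $M_j\in\KK$ converge in the Gromov-Hausdorff sense to $X$.
Then $X$ is bi-H\"older homeomorphic to a flat torus, $T^k$, with
$0\le k\le 2n$. Along a subsequence there are fiber bundle projections
$M_j\to X$, with fiber $T^{2n-k}$, which are $\vare_j$
Gromov-Hausdorff approximations with $\vare_j\to 0$. Every pointed
limit of the universal covers of the $M_j$ is homeomorphic to
$\R^{2n}$.
\end{thm}

In particular, the orbifold points allowed by Zhou's theorem never
occur. For Riemannian tori with a two sided bound the answer is the
opposite one:

\begin{thm}\label{thm-two-sided}
Let $m\ge 5$ and $2\le p\le m-3$. There exist $K,D,V>0$ and smooth
metrics, $g_j$, on $T^m$ with
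\be
|\Ric_{g_j}|\le K,\qquad \diam(T^m,g_j)\le D,\qquad \vol(T^m,g_j)\ge V,
\ee
which converge in the Gromov-Hausdorff sense to a space, $X$, that is
homotopy equivalent to $T^m\vee S^{p+1}$ and is not a rational
homology manifold. The universal covers converge to a space which is
not contractible.
\end{thm}

Combined with \cite{BNS} and \cite{Zhou}, this shows that $m$
dimensional tori are stable under a two sided Ricci bound exactly when
$m\le 4$. It also limits the scope of a recent theorem of J.~Wang,
conjectured by Rong: for closed aspherical manifolds with sectional
curvature bounded below and bounded diameter, limits of the universal
covers are contractible manifolds \cite{Wang}. The curvature
hypothesis there cannot be replaced by a two sided Ricci bound.

The analytic tools behind Theorem~\ref{main-thm} are known on a fixed
K\"ahler manifold. Guedj, Guenancia and Zeriahi combined the theorems
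of Berndtsson and Demailly-Koll\'ar to pass from a bounded potential
and a lower Ricci bound to higher integrability of the volume form
\cite{GGZ}. Ko{\l}odziej passed from higher integrability to a
H\"older potential \cite{Kol-Holder}, and Y.~Li passed from a H\"older
potential to a H\"older distance \cite{YLi}. What we add is that on a
torus the potential is automatically bounded
[Proposition~\ref{prop-potential}], and that each later step can be
carried out on balls of a fixed size in the universal cover. The
constants then do not depend on the lattice, and so collapse does no
harm. Theorem~\ref{thm-two-sided} is a short construction based on
B\"ohm's Ricci flat metrics. It transplants into a torus the
degeneration that he found on spheres \cite{Bohm-1}.

We review the results we need in Section~\ref{sect-background}. In
Section~\ref{sect-prop} we bound the metric from below and bound its
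potential. Theorem~\ref{main-thm} is proven in
Section~\ref{sect-holder}, Theorem~\ref{thm-limit} in
Section~\ref{sect-limits}, and Theorem~\ref{thm-two-sided} in
Section~\ref{sect-two-sided}, which may be read on its own. Two
problems that we have not resolved are stated as
Question~\ref{q-exponent} and Question~\ref{q-four}.

\section{Background}\label{sect-background}

In this section we collect theorems from comparison geometry and
pluripotential theory, and put them in the form that we will use. We
write $B_r(z)$ for Euclidean balls in $\CC^n$ and $\lambda$ for
Lebesgue measure. Our Laplacian is $\Delta=\operatorname{div}\nabla$.

\subsection{Estimates under a Lower Ricci Bound}

The first part of the next theorem comes from Gallot's Sobolev
inequality by Moser iteration \cite{Gallot} (c.f.\ \cite{Petersen}).
The second part is from \cite{Li-Yau}. Neither requires a lower bound
on volume.

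\begin{thm}[Gallot, Li-Yau]\label{thm-mean-value}
Let $(N^m,g)$ be a closed connected manifold with $\Ric\ge -Kg$ and
$\diam(N)\le D$. If $u\ge 0$ is smooth and $\Delta u\ge -Lu$ for a
constant $L\ge 0$, then
\be\label{mean-value}
\sup_N u\le \frac{C(m,K,D,L)}{\vol(N)}\int_N u.
\ee
The first nonzero eigenvalue of $-\Delta$ is at least $c(m,K,D)>0$.
\end{thm}

\begin{lem}\label{lem-osc}
On such a manifold, every smooth function satisfies
$\osc u\le C(m,K,D)\sup|\Delta u|$.
\end{lem}

\begin{proof}
We may assume that $|\Delta u|\le 1$ and $\int u=0$. Since
$c\int u^2\le -\int u\Delta u\le\int|u|$, the average of $u^2$ is at
most $c^{-2}$. Moreover $\Delta(1+u^2)\ge -2|u|\ge -(1+u^2)$. Now
apply (\ref{mean-value}) to $1+u^2$.
\end{proof}

\subsection{Integrability of Plurisubharmonic Functions}

Let $u$ be plurisubharmonic on a domain $\Omega\subset\CC^n$, and let
$E\subset\Omega$ be compact. Set
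\be
c_E(u)=\sup\left\{c\ge 0:\ e^{-cu}
\textrm{ is integrable on a neighborhood of } E\right\}.
\ee
The openness conjecture was proven in \cite{Berndtsson}:

\begin{thm}[Berndtsson]\label{thm-open}
If $e^{-u}$ is locally integrable on $\Omega$, then $c_E(u)>1$.
\end{thm}

We also need the Main Theorem of \cite{DK}:

\begin{thm}[Demailly-Koll\'ar]\label{thm-DK}
If plurisubharmonic functions $u_j$ converge to $u$ in
$L^1_{loc}(\Omega)$ and $0<c<c_E(u)$, then $e^{-cu_j}\to e^{-cu}$ in
$L^1$ on a neighborhood of $E$.
\end{thm}

Together these give a uniform statement, by the compactness argument
used in \cite{GGZ}:

\begin{lem}\label{lem-uniform}
Given $n\in\N$ and $R,L>0$, there exist $s>1$ and $C>0$ with the
following property. If $u$ is plurisubharmonic on $B_{2R}(0)$, with
$u\le L$ and $\int_{B_{2R}(0)}e^{-u}\,d\lambda\le L$, then
\be
\int_{B_R(0)}e^{-su}\,d\lambda\le C.
\ee
\end{lem}

\begin{proof}
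Otherwise there are $u_j$ satisfying the hypotheses with
\be\label{contra}
\int_{B_R(0)}e^{-(1+1/j)u_j}\,d\lambda>j.
\ee
The $u_j$ are bounded above, and the bound on $\int e^{-u_j}$ keeps
them from tending to $-\infty$ locally uniformly. So a subsequence
converges in $L^1_{loc}$ and almost everywhere to a plurisubharmonic
function, $u$. By Fatou's Lemma $e^{-u}$ is integrable. Let
$E=\bar{B}_R(0)$, and use Theorem~\ref{thm-open} to choose
$c\in(1,c_E(u))$. By Theorem~\ref{thm-DK} the integrals
$\int_Ee^{-cu_j}$ are bounded for large $j$ in our subsequence. Since
$e^{-(1+1/j)u_j}\le 1+e^{-cu_j}$ once $1+1/j\le c$, this contradicts
(\ref{contra}).
\end{proof}

\subsection{The Complex Monge-Amp\`ere Operator}

For a continuous plurisubharmonic function, $u$, Bedford and Taylor
defined the measure $(\ddb u)^n$. They proved that
$(\ddb(u+w))^n\ge(\ddb w)^n$ for any two such functions, as well as
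the following comparison principle \cite{BT}:

\begin{thm}[Bedford-Taylor]\label{thm-comparison}
Let $U\subset\CC^n$ be bounded and open, and let
$u_1,u_2\in C(\bar{U})$ be plurisubharmonic on $U$. If $u_1\le u_2$ on
$\partial U$ and $(\ddb u_1)^n\ge(\ddb u_2)^n$ on $U$, then
$u_1\le u_2$ on $U$.
\end{thm}

We use Ko{\l}odziej's estimate only on a ball \cite{Kol-Acta}:

\begin{thm}[Ko{\l}odziej]\label{thm-kol}
Let $B\subset\CC^n$ be a ball of radius $R$, let $s>1$, and let
$0\le f\in L^s(B)$. There is a plurisubharmonic function,
$w\in C(\bar{B})$, with $w=0$ on $\partial B$, such that
\be
(\ddb w)^n=f\,(\ddb|z|^2)^n \quad\textrm{ and }\quad
0\le -w\le C(n,s,R)\,\|f\|_{L^s(B)}^{1/n}.
\ee
\end{thm}

\subsection{Sequences of Flat Tori}

The limits of flat tori are classical. We recall the proof because we
need the maps.

\begin{lem}\label{lem-flat}
Let $N_j=\R^m/\Lambda_j$ be flat tori with bounded diameter. After
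passing to a subsequence, there are a flat torus, $(T^k,d_T)$, and
affine bundle projections, $\pi_j:N_j\to T^k$, with fiber $T^{m-k}$,
such that
\be
\sup_{x,y\in N_j}\left|d_{N_j}(x,y)-d_T(\pi_jx,\pi_jy)\right|\to 0.
\ee
\end{lem}

\begin{proof}
By Hermite's inequality, $\Lambda_j$ has a basis with
$\prod_i|e_i^j|\le c_m\vol(N_j)$. So $|e_i^j|$ is at most $c_m$ times
the distance from $e^j_i$ to the span of the other basis vectors, and
that distance is at most $2\diam(N_j)$. Along a subsequence the
lengths $|e_i^j|$ converge, and the unit vectors $e_i^j/|e_i^j|$
converge to a basis. Order the vectors so that $|e^j_i|\to 0$ exactly
when $i>k$.

Let $\pi_j:N_j\to\R^k/\Z^k$ record the first $k$ coordinates in this
basis. Its fibers are tori whose diameters tend to $0$. It is a
Riemannian submersion for the flat metric given by the Gram matrix of
the components of $e_1^j,\dots,e_k^j$ orthogonal to the fibers. These
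Gram matrices converge to a positive definite matrix, which defines
$d_T$.
\end{proof}

\section{Properties of K\"ahler Tori}\label{sect-prop}

In this section and the next we fix $(M,g,\omega)\in\KK$. The letter
$C$ denotes a constant which depends only on $n$, $K$ and $D$, and
which may change from line to line.

\subsection{The Flat Metric in the K\"ahler Class}

The following fact is due to Catanese \cite{Catanese}.

\begin{lem}\label{lem-torus}
$M$ is biholomorphic to a complex torus, $\CC^n/\Lambda$.
\end{lem}

\begin{proof}
The Albanese torus of $M$ has complex dimension $n$, and the Albanese
map, $a$, induces an isomorphism on $H_1(\,\cdot\,;\Z)$. Both spaces
are aspherical with abelian fundamental group, so $a$ is a homotopy
equivalence. Thus $a$ has degree one, and $[\omega]=a^*\xi$ for some
real cohomology class $\xi$. If a fiber of $a$ contained an
irreducible subvariety, $Z$, of dimension $l>0$, we would have
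\be
0<\int_Z\omega^l=\langle\xi^l,a_*[Z]\rangle=0.
\ee
So $a$ is a finite holomorphic map of degree one between complex
manifolds. It is therefore bijective, and hence biholomorphic.
\end{proof}

The form $\omega_0$ is the average of $\omega$ over all translations.
It is positive and cohomologous to $\omega$. We choose linear
coordinates on $\CC^n$ in which
\be
\omega_0=\ddb|z|^2,
\ee
so that $g_0$ is twice the Euclidean metric. Using the
$\partial\bar\partial$-Lemma, we define smooth functions $\varphi$ and
$F$ on $M$ by
\be\label{defn-phi-F}
\omega=\omega_0+\ddb\varphi,\qquad \max\varphi=0,\qquad
\omega^n=e^F\omega_0^n.
\ee
We use the same letters for their $\Lambda$ periodic lifts to $\CC^n$.
The Ricci form of $\omega$ is $-\ddb F$, so our curvature hypothesis
reads
\be\label{ricci-form}
-\ddb F\ge -K\omega.
\ee

\subsection{A Lower Bound on the Metric}

The next proposition rests on the fact that the $L^2$ norm of a
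holomorphic one form depends only on the K\"ahler class.

\begin{prop}\label{prop-lower}
We have $\omega_0\le C\omega$. In particular
\be\label{lower}
d_0\le Cd,\qquad \diam(M,g_0)\le C \qquad\textrm{and}\qquad F\ge -C.
\ee
\end{prop}

\begin{proof}
Let $\theta$ be a $(1,0)$ form with constant coefficients. At each
point,
\be
|\theta|^2_\omega\,\omega^n
=n\,i\theta\wedge\bar\theta\wedge\omega^{n-1},
\ee
and the same identity holds for $\omega_0$. Since
$\theta\wedge\bar\theta$ is closed and $[\omega]=[\omega_0]$, Stokes'
Theorem gives
\be\label{cohomological}
\frac{\int_M|\theta|_\omega^2\,\omega^n}{\int_M\omega^n}
=\frac{\int_M|\theta|_{\omega_0}^2\,\omega_0^n}{\int_M\omega_0^n}
=|\theta|^2_{\omega_0}.
\ee
A holomorphic form on a compact K\"ahler manifold is harmonic. So
Bochner's formula gives
$\Delta_g|\theta|_\omega^2\ge -2K|\theta|_\omega^2$. By
(\ref{mean-value}) and (\ref{cohomological}),
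\be
\sup_M|\theta|_\omega^2\le C\,|\theta|_{\omega_0}^2.
\ee
Every $(1,0)$ covector is the value of some such $\theta$. Passing
from covectors to vectors reverses the inequality, and we obtain
$\omega_0\le C\omega$.
\end{proof}

\subsection{Bounds on the Potential and on Volumes}

We now draw two consequences which do not involve the size of the
lattice.

\begin{prop}\label{prop-potential}
There is a constant, $A=A(n,K,D)$, such that $|\varphi|\le A$.
Moreover, for all $z_0\in\CC^n$ and $r>0$,
\be\label{volume}
\int_{B_r(z_0)}e^F\,d\lambda\le C(1+r)^{2n}.
\ee
\end{prop}

\begin{proof}
Taking the trace of (\ref{defn-phi-F}) with respect to $\omega$, we
get
\be
\tfrac12\Delta_g\varphi=n-\tr_\omega\omega_0.
\ee
By Proposition~\ref{prop-lower}, $0<\tr_\omega\omega_0\le C$. So
Lemma~\ref{lem-osc} bounds the oscillation of $\varphi$, and
$\max\varphi=0$.

Let $P$ be the Dirichlet fundamental domain of $\Lambda$. By
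(\ref{lower}) its Euclidean diameter is at most $C$. Since
$\int_M\omega^n=\int_M\omega_0^n$, the integral of $e^F$ over each
lattice translate of $P$ equals $\lambda(P)$. The translates which
meet $B_r(z_0)$ cover this ball, have disjoint interiors, and lie in
$B_{r+C}(z_0)$. Hence the integral in (\ref{volume}) is at most
$\lambda(B_{r+C}(z_0))$.
\end{proof}

\section{K\"ahler Tori are Uniformly Bi-H\"older to Flat Tori}
\label{sect-holder}

In this section we prove Theorem~\ref{main-thm}, working on the
universal cover. We fix the radius
\be\label{defn-R}
R=\sqrt{2A+1}.
\ee
Given a center, $z_0\in\CC^n$, we use the potential
\be\label{defn-v}
v(z)=|z-z_0|^2+\varphi(z),\qquad\textrm{ so that }\quad \ddb v=\omega.
\ee

\subsection{Higher Integrability of the Volume Form}

Here we use the lower Ricci bound a second time, in the form
(\ref{ricci-form}).

\begin{prop}\label{prop-Ls}
There exists $s=s(n,K,D)>1$ such that
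\be
\|e^F\|_{L^s(B_R(z_0))}\le C\qquad\forall z_0\in\CC^n.
\ee
\end{prop}

\begin{proof}
By (\ref{ricci-form}) and (\ref{defn-v}), the function $u=Kv-F$ is
plurisubharmonic. On $B_{2R}(z_0)$ we have $|v|\le 4R^2+A$, and
therefore
\be\label{u-and-F}
C^{-1}e^F\le e^{-u}\le Ce^F.
\ee
So $u\le C$ on this ball by (\ref{lower}), and
$\int_{B_{2R}(z_0)}e^{-u}\,d\lambda\le C$ by (\ref{volume}). The
proposition follows from Lemma~\ref{lem-uniform} and (\ref{u-and-F}).
\end{proof}

\subsection{H\"older Continuity of the Potential}

Next we compare $\varphi$ with its own translates.

\begin{prop}\label{prop-holder}
There exists $\gamma=\gamma(n,K,D)\in(0,1)$ such that
\be
|\varphi(z+h)-\varphi(z)|\le C|h|^\gamma
\qquad\forall z\in\CC^n,\ |h|\le 1.
\ee
\end{prop}

\begin{rmrk}
On a fixed torus this follows from Ko{\l}odziej's theorem
\cite{Kol-Holder}. We need constants which are independent of
$\Lambda$, so we give a direct proof. It localizes at an extremal
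point, as in B{\l}ocki's proof of the uniform estimate \cite{Blocki}.
\end{rmrk}

\begin{proof}
Let $\varphi_h(z)=\varphi(z+h)$. The function $\varphi_h-\varphi$ is
periodic, so it attains its maximum, $\delta$, at some point, $z_0$.
Since $h$ may be replaced by $-h$, it is enough to show that
$\delta\le C|h|^\gamma$. We may assume $\delta>0$. As
$\delta\le 2A<R^2$, we have
\be
\vare:=\frac{\delta}{2R^2}\in(0,1/2).
\ee
Take $v$ as in (\ref{defn-v}) with this center, let $B=B_R(z_0)$, and
define
\be
\psi=(1-\vare)\left(|z-z_0|^2+\varphi_h\right)-\delta+\vare(A+1).
\ee
The form $\ddb\psi$ is $(1-\vare)$ times a translate of $\omega$, so
$\psi$ is plurisubharmonic. We compute
\be\label{difference}
\psi-v=\left(\varphi_h-\varphi-\delta\right)
+\vare\left(A+1-\varphi_h-|z-z_0|^2\right).
\ee
By (\ref{defn-R}) we have $1\le A+1-\varphi_h\le R^2$. Thus
$\psi\le v$ on $\partial B$, and
\be\label{at-center}
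\psi(z_0)-v(z_0)\ge\vare.
\ee
Let $U=\{z\in B:\ \psi(z)>v(z)\}$. Then $z_0\in U$, and $\psi\le v$ on
$\partial U$.

We first show that $U$ is small. By (\ref{difference}),
\be
\varphi_h-\varphi>\delta-\vare R^2=\delta/2\quad\textrm{ on } U.
\ee
The function $v+A$ is nonnegative and subharmonic, and it is at most
$C$ on $B_{R+2}(z_0)$. Caccioppoli's inequality therefore bounds the
Euclidean gradient of $v$, and hence that of $\varphi$, in
$L^2(B_{R+1}(z_0))$. It follows that
\be\label{U-small}
\lambda(U)\le\frac{2}{\delta}\int_B|\varphi_h-\varphi|\,d\lambda
\le\frac{2|h|}{\delta}\int_{B_{R+1}(z_0)}|\nabla\varphi|\,d\lambda
\le\frac{C|h|}{\delta}.
\ee

We next show that $U$ cannot be too small. Let $s$ be as in
Proposition~\ref{prop-Ls}, and set
\be
s'=\frac{1+s}{2}\qquad\textrm{ and }\qquad
\sigma=\frac1n\left(\frac1{s'}-\frac1s\right)>0.
\ee
Apply Theorem~\ref{thm-kol} on $B$, with exponent $s'$, to the
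function $f$ which equals $e^F$ on $U$ and vanishes elsewhere. By
H\"older's inequality and Proposition~\ref{prop-Ls}, the solution
satisfies
\be\label{w-small}
0\le -w\le C\|f\|_{L^{s'}(B)}^{1/n}\le C\lambda(U)^\sigma.
\ee
On $\partial U$ we have $\psi+w\le v$, while on $U$ we have
\be
\left(\ddb(\psi+w)\right)^n\ge(\ddb w)^n=e^F\omega_0^n=(\ddb v)^n.
\ee
By Theorem~\ref{thm-comparison}, $\psi+w\le v$ on $U$. Evaluating this
at $z_0$, and applying (\ref{at-center}), (\ref{w-small}) and
(\ref{U-small}) in turn, we obtain
\be
\frac{\delta}{2R^2}=\vare\le -w(z_0)
\le C\left(\frac{|h|}{\delta}\right)^\sigma.
\ee
So $\delta\le C|h|^\gamma$ with $\gamma=\sigma/(1+\sigma)$.
\end{proof}

\subsection{Estimating Distances}

Let $\tilde d$ be the distance on $\CC^n$ defined by the lift of $g$.
The upper bound below is obtained by the argument of Y.~Li \cite{YLi}.

\begin{prop}\label{prop-cover}
With $\alpha=\gamma/2$, we have
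\be\label{cover}
C^{-1}|z-z'|\le\tilde d(z,z')\le C\left(|z-z'|^\alpha+|z-z'|\right)
\qquad\forall z,z'\in\CC^n.
\ee
\end{prop}

\begin{proof}
The lower bound follows from Proposition~\ref{prop-lower}. For the
upper bound, fix $z$ and consider the locally Lipschitz function
$f=\tilde d(z,\cdot)$. In this proof $\nabla$ and $\Delta$ are
Euclidean. The trace of $g$ with respect to the Euclidean metric is
$\Delta v$, for any choice of center in (\ref{defn-v}). Since
$|df|_g\le 1$, we have $|\nabla f|^2\le\Delta v$ almost everywhere.

Let $z_0\in\CC^n$ and $r\le 1/2$. Choose a smooth cutoff,
$\zeta\ge 0$, which equals $1$ on $B_r(z_0)$, is supported in
$B_{2r}(z_0)$, and has $|\Delta\zeta|\le Cr^{-2}$. By
Proposition~\ref{prop-holder}, $|v-v(z_0)|\le Cr^\gamma$ on
$B_{2r}(z_0)$. Hence
\be
\int_{B_r(z_0)}|\nabla f|^2\,d\lambda
\le\int\zeta\,\Delta v\,d\lambda
=\int\left(v-v(z_0)\right)\Delta\zeta\,d\lambda
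\le Cr^{2n-2+\gamma}.
\ee
By the Cauchy-Schwarz inequality,
$\int_{B_r(z_0)}|\nabla f|\,d\lambda\le Cr^{2n-1+\alpha}$ for all such
balls. Morrey's Lemma \cite[Theorem 7.19]{GT} now gives
\be
\tilde d(z,z')=f(z')-f(z)\le C|z-z'|^\alpha
\qquad\textrm{ when } |z-z'|\le 1/4.
\ee
For points which are farther apart, we subdivide the segment joining
them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
The lower bound in (\ref{bi-holder}) is part of (\ref{lower}). For the
upper bound, lift $x$ and $y$ to points which realize $d_0(x,y)$ and
apply (\ref{cover}). Since $d_0\le C$, the linear term is absorbed by
the H\"older term.

Now suppose that $\Ric_g\le Kg$ as well. Taking the trace of the Ricci
form gives $|\Delta_gF|\le 2nK$. The function $F$ vanishes somewhere,
because $\int_Me^F\omega_0^n=\int_M\omega_0^n$. So $F\le C$ by
Lemma~\ref{lem-osc}. The eigenvalues of $\omega$ with respect to
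$\omega_0$ are bounded below by Proposition~\ref{prop-lower}, and
their product is $e^F$. Therefore they are also bounded above.
\end{proof}

\subsection{An Example with a Cone Point}\label{subsect-cone}

Here are the details of Example~\ref{ex-cone}. Let
$M=\CC/(4\Z+4i\Z)$, and let $\chi$ be a smooth cutoff which equals $1$
where $|z|\le 1/2$ and is supported where $|z|<1$. For
$\vare\in(0,1)$ set
\be
g_\vare=e^{F_\vare}|dz|^2\quad\textrm{ where }\quad
F_\vare=(\beta-1)\,\chi\,\log\left(|z|^2+\vare^2\right).
\ee
Where $|z|\le 1/2$ the function $F_\vare$ is superharmonic, so the
curvature is nonnegative. Elsewhere the metrics converge smoothly as
$\vare\to 0$. So the curvatures are bounded below. For $|z|\le 1/2$,
rotational symmetry gives
\be
d_{g_\vare}(0,z)=\int_0^{|z|}(r^2+\vare^2)^{(\beta-1)/2}\,dr
\ \nearrow\ |z|^\beta/\beta\qquad\textrm{ as }\vare\to 0.
\ee
Thus the diameters are bounded. The areas converge to a finite
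positive limit, so the flat metrics in these K\"ahler classes converge
as well. Consequently (\ref{bi-holder}) can hold uniformly in $\vare$
only when $\alpha\le\beta$. Products with a flat torus give examples
in every dimension.

\begin{question}\label{q-exponent}
Our exponent comes from the compactness argument in
Lemma~\ref{lem-uniform}. What is the best exponent in
(\ref{bi-holder}) as a function of $n$ and $KD^2$?
\end{question}

\section{Limits of K\"ahler Tori are Tori}\label{sect-limits}

In this section we pass the estimates (\ref{bi-holder}) and
(\ref{cover}) to the limit.

\begin{proof}[Proof of Theorem~\ref{thm-limit}]
By (\ref{lower}) the flat metrics on the $M_j$ have bounded diameter.
Pass to a subsequence, and let $\pi_j:M_j\to T^k$ be the maps given by
Lemma~\ref{lem-flat}. Let $\Phi_j:X\to(M_j,g_j)$ be Gromov-Hausdorff
approximations whose errors tend to $0$, and set
$f_j=\pi_j\circ\Phi_j$. By (\ref{bi-holder}) there are $\eta_j\to 0$
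such that $f_j(X)$ is $\eta_j$ dense in $T^k$ and
\be
C^{-1}d_T(f_jx,f_jy)-\eta_j\le d_X(x,y)
\le C\,d_T(f_jx,f_jy)^\alpha+\eta_j\qquad\forall x,y\in X.
\ee
Choose a further subsequence along which the $f_j$ converge on a
countable dense subset of $X$. By the first inequality they then
converge uniformly to a map, $f:X\to T^k$, and
\be
C^{-1}d_T(fx,fy)\le d_X(x,y)\le C\,d_T(fx,fy)^\alpha.
\ee
The image of $f$ is compact and dense, so $f$ is a bi-H\"older
homeomorphism.

The maps $\Psi_j=f^{-1}\circ\pi_j:M_j\to X$ are bundle projections
with fiber $T^{2n-k}$. Given $y\in M_j$, choose $x\in X$ such that
$\Phi_jx$ lies within $o(1)$ of $y$. Then $\pi_jy$ lies within $o(1)$
of $fx$. Since $f^{-1}$ is uniformly continuous, $\Psi_jy$ lies within
$o(1)$ of $x$. These errors are uniform in $y$. So the distortion of
the surjection $\Psi_j$ tends to $0$, because that of $\Phi_j$ does.

Finally, consider the universal covers, with their base points
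translated to the origin. They are $(\CC^n,\tilde d_j)$, where every
$\tilde d_j$ satisfies (\ref{cover}). By the Arzel\`a-Ascoli Theorem,
any subsequence has a further subsequence along which the $\tilde d_j$
converge locally uniformly to a distance, $\tilde d_\infty$, that also
satisfies (\ref{cover}). This distance induces the usual topology. By
the lower bound in (\ref{cover}), the $\tilde d_j$ balls of a given
radius about the origin lie in a fixed compact set. So
$(\CC^n,\tilde d_\infty,0)$ is the pointed Gromov-Hausdorff limit.
\end{proof}

\section{Tori with Bounded Ricci Curvature whose Limit is not a Torus}
\label{sect-two-sided}

In this section we prove Theorem~\ref{thm-two-sided} by shrinking a
null homotopic sphere in $T^m$ to a point. The metrics will be Ricci
flat near this sphere and will converge smoothly away from it. We
write $q=m-1-p$, so that $p,q\ge 2$.

\subsection{Ricci Flat Metrics Near a Shrinking Sphere}

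We begin with the metrics found in \cite{Bohm-1} and \cite{Bohm-2}.

\begin{thm}[B\"ohm]\label{thm-bohm}
For $p,q\ge 2$ there is a smooth complete Ricci flat metric on
$\R^{q+1}\times S^p$ of the form
\be
h=dt^2+a(t)^2g_{S^q}+b(t)^2g_{S^p},
\ee
where $t\in[0,\infty)$ is the radial coordinate on $\R^{q+1}$,
$a(0)=0$ and $b(0)=1$.
\end{thm}

Rescaling gives the smooth Ricci flat metrics
\be
h_\vare=dt^2+\vare^2a(t/\vare)^2g_{S^q}+\vare^2b(t/\vare)^2g_{S^p},
\ee
in which the sphere $\{t=0\}$ has radius $\vare$. The next lemma is
also B\"ohm's. We include a proof of the version that we need.

\begin{lem}\label{lem-cone}
As $\vare\to 0$, the $h_\vare$ converge smoothly on compact subsets of
$\{t>0\}$ to the cone metric
\be
h_0=dt^2+t^2\left(\frac{q-1}{m-2}\,g_{S^q}
+\frac{p-1}{m-2}\,g_{S^p}\right).
\ee
\end{lem}

\begin{proof}
Set $\ell=p+q$, $x=a'/a$, $y=b'/b$ and $H=qx+py$. The equation
$\Ric_h=0$ reads
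\be\label{ode}
x'+Hx=\frac{q-1}{a^2},\qquad y'+Hy=\frac{p-1}{b^2},\qquad
H'+qx^2+py^2=0.
\ee
Let $\rho=(a^qb^p)^{1/\ell}$, so that $\rho'/\rho=H/\ell$. Using
$qx^2+py^2=H^2/\ell+pq(x-y)^2/\ell$, we deduce from (\ref{ode}) that
\be\label{concave}
\rho''=-\frac{pq}{\ell^2}\,(x-y)^2\rho
\ee
and
\be\label{constraint}
\ell(\ell-1)(\rho')^2=q(q-1)\left(\frac ba\right)^{2p/\ell}
+p(p-1)\left(\frac ab\right)^{2q/\ell}
+\frac{pq}{\ell}\,\rho^2(x-y)^2.
\ee
By (\ref{concave}), $\rho$ is a positive concave function on
$(0,\infty)$. So $\rho'$ decreases to a limit, $c\ge 0$. The right
side of (\ref{constraint}) has a positive lower bound, and thus $c>0$.
For $t\ge 1$ the left side is bounded, so $a/b$, $b/a$ and $\rho(x-y)$
are bounded. So is $\rho H=\ell\rho'$. Hence, for $t\ge 1$, the
functions $a$ and $b$ are comparable to $t$ and have bounded
derivatives.

The rescaled functions $\vare a(t/\vare)$ and $\vare b(t/\vare)$ also
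solve (\ref{ode}). By these bounds, every sequence $\vare\to 0$ has a
subsequence along which they converge smoothly, on compact subsets of
$(0,\infty)$, to a positive solution with $\rho=ct$. For this
solution, (\ref{concave}) forces $x=y=1/t$. Then (\ref{ode}) gives
$a^2=(q-1)t^2/(\ell-1)$ and $b^2=(p-1)t^2/(\ell-1)$. Since
$\ell-1=m-2$, every such limit is $h_0$.
\end{proof}

\subsection{Constructing the Sequence and its Limit}

Fix a flat metric, $\bar g$, on $T^m$. Let $S\subset T^m$ be a round
$p$ dimensional sphere lying in a small ball. Its normal bundle is
trivial, so we may identify a tubular neighborhood of $S$ inside that
ball with $\{t<3\}\subset\R^{q+1}\times S^p$. Let
$\chi:[0,3)\to[0,1]$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$
on $[2,3)$. Define
\be\label{glued}
g_\vare=\chi(t)\,h_\vare+(1-\chi(t))\,\bar g
\ee
on this neighborhood, and $g_\vare=\bar g$ elsewhere. For $\vare>0$
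this is a smooth metric on $T^m$. Using $h_0$ in (\ref{glued}) gives a
smooth metric, $g_\infty$, on $T^m\setminus S$.

Let $X$ be the metric completion of $(T^m\setminus S,g_\infty)$. Since
$g_\infty$ is a cone metric where $t\le 1$, the completion adds a
single point, $o$, and the distance to $o$ is $t$ in that region. So
$X$ is homeomorphic to $T^m/S$. We write $\pi:T^m\to X$ for the
quotient map.

\begin{proof}[Proof of Theorem~\ref{thm-two-sided}]
We take $g_j=g_{\vare_j}$ with $\vare_j\to 0$. These metrics are Ricci
flat where $t\le 1$. On the complement of $\{t<1/2\}$ they converge
smoothly to $g_\infty$, by Lemma~\ref{lem-cone}. This gives the two
sided Ricci bound and the lower bound on volume.

To prove convergence, fix $\delta\in(0,1/2)$ and let
$N_\delta=\{t\le\delta\}$. The set $\pi(N_\delta)$ has diameter at
most $2\delta$ in $X$. Every point of $N_\delta$ lies within $g_j$
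distance $\delta$ of $S$, which is a round sphere of radius $\vare_j$.
So for large $j$ the $g_j$ diameter of $N_\delta$ is at most
$3\delta$. For large $j$ we also have
\be
(1+\delta)^{-2}g_\infty\le g_j\le(1+\delta)^2g_\infty
\quad\textrm{ on } T^m\setminus N_\delta.
\ee
Take a path in either space. We measure it in the other metric before
its first visit to $N_\delta$ and after its last visit, and we join
these two visits by a path of length at most $3\delta$. This yields
\be\label{paths}
d_{g_j}(x,y)\le(1+\delta)\,d_X(\pi x,\pi y)+3\delta,\qquad
d_X(\pi x,\pi y)\le(1+\delta)\,d_{g_j}(x,y)+3\delta.
\ee
Since $X$ is compact and $\delta$ is arbitrary, the diameters are
bounded and $(T^m,g_j)$ converges to $X$.

The inclusion $S\subset T^m$ is a null homotopic cofibration.
Therefore
\be
X\cong T^m/S\simeq T^m\cup\operatorname{Cone}(S)\simeq T^m\vee S^{p+1}.
\ee
This wedge retracts onto $S^{p+1}$, so $\pi_{p+1}(X)\ne 0$. A
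neighborhood of $o$ is a cone over $S^q\times S^p$, and hence
\be
H_{p+1}(X,X\setminus\{o\};\mathbb{Q})\cong
H_p(S^q\times S^p;\mathbb{Q})\ne 0.
\ee
As $p+1<m$, the space $X$ is not a rational homology manifold.

The universal cover, $Y$, of $X$ is obtained from $\R^m$ by collapsing
each lift of $S$ to its own point. Distinct lifts of $N_\delta$ are at
distance at least $1$ from one another, for the lift of each $g_j$ and
for the lift of $g_\infty$. So a path of length $L$ meets at most
$1+L$ of them. Modifying the path at each of these in turn, we obtain
(\ref{paths}) on the universal covers, with $3\delta$ replaced by
$3\delta(1+L)$, where $L$ is the distance appearing on the right. Thus
the universal covers converge to $Y$ in the pointed Gromov-Hausdorff
sense. Since $\pi_{p+1}(Y)=\pi_{p+1}(X)\ne 0$, the space $Y$ is not
contractible.
\end{proof}

\begin{rmrk}
Taking products with shrinking flat tori, we obtain sequences on
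$T^m$, with bounded Ricci curvature and bounded diameter, whose limits
are not tori and have any prescribed dimension from $5$ to $m$.
\end{rmrk}

\begin{question}\label{q-four}
Suppose that tori of dimension $m\ge 5$, with bounded Ricci curvature
and bounded diameter, collapse to a space of dimension four. Must this
space be a torus?
\end{question}

\end{document}
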